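\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}\newcommand{\FF}{\mathbb F}
\newcommand{\V}{\mathcal V}\newcommand{\tV}{\widetilde{\mathcal V}}
\newcommand{\F}{\mathcal F}\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\fa}{\mathfrak a}\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}\newcommand{\fp}{\mathfrak p}
\newcommand{\fL}{\mathfrak L}\newcommand{\fH}{\mathfrak H}
\newcommand{\p}{\partial}\newcommand{\eps}{\varepsilon}
\newcommand{\cycl}{\mathrm{cycl}}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Res}{Res}
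\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\rk}{rank}

\title{On classification of integrable systems\\ of evolution equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove a converse to the Drinfeld--Sokolov construction. An $S$-integrable hierarchy in any number of unknowns, whose leading matrices have constant eigenvalues and simple joint spectrum, is governed by a root system with a regular automorphism. It carries a transitive action of a loop algebra, has a recursion operator and compatible Poisson structures, and has a symmetry of order $2$, $3$, $5$ or $7$.
\end{abstract}

\section{Introduction}

Recall that a system of evolution equations for $u=(u_1,\dots,u_\ell)$ has the form $\frac{du}{dt}=G$, where $G\in\V^\ell$ and $\V$ is an algebra of differential functions. Here $\V$ will consist of the holomorphic functions on a product of discs (or planes) with coordinates $u_i^{(j)}$, each function depending on finitely many of them. It contains the differential polynomials, and has the derivation $D$ given by $Du_i^{(j)}=u_i^{(j+1)}$. To $G$ one attaches a vector field and a matrix differential operator,
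\[
\p_G=\sum_{i,j}(D^jG_i)\frac{\p}{\p u_i^{(j)}},\qquad
G_*=\sum_j\frac{\p G}{\p u^{(j)}}D^j .
\]
Two systems \emph{commute} if their vector fields do.

Fix integers $\Delta_1,\dots,\Delta_\ell$ and put $D^\Delta=\diag(D^{\Delta_i})$. If
\[
D^{-\Delta}G_*D^{\Delta}=A_GD^m+\text{lower terms},\qquad A_G\ne0,
\]
we call $m$ the \emph{order} of $G$ and $A_G$ its \emph{leading matrix}. We call $G$ \emph{non-degenerate} if $A_G$ is invertible. The usual notions correspond to $\Delta=0$. For equations on a $W$-algebra one takes the conformal weights.

A \emph{hierarchy} is a set $\F\subset\V^\ell$ of pairwise commuting systems of order $\ge2$. A \emph{symmetry} of it is an element of $\V^\ell$ commuting with all of $\F$. We call the hierarchy \emph{regular} if:
\begin{enumerate}
\item[(i)] there is $T_0\in GL_\ell(\V)$ such that $T_0^{-1}A_GT_0=\diag(e_1(G),\dots,e_\ell(G))$ is constant for all $G\in\F$, and for $a\neq b$ we have $e_a(G)\ne e_b(G)$ for some $G\in\F$;
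\item[(ii)] $\F$ has non-degenerate elements of arbitrarily high order.
\end{enumerate}
Condition (i) holds, after shrinking the discs, as soon as one leading matrix has distinct non-zero constant eigenvalues.

A regular hierarchy has $\ell$ series of conserved densities, called \emph{canonical} \cite{MSY}; their construction is recalled in Section \ref{sec:2}. We call the hierarchy \emph{$S$-integrable} if these densities have unbounded order in every direction:
\begin{enumerate}
\item[(iii)] for every non-zero column $P\in\V((D^{-1}))^\ell$, the orders of the operators $(\delta h/\delta u)_*\circ P$, where $h$ runs over the canonical densities, are unbounded.
\end{enumerate}
For $\ell=1$ this is the usual way to separate equations like KdV from linear equations and Burgers' equation, cf.\ \cite[Definition 7]{HS}. For $\ell>1$ it also excludes the addition of linear equations to a given system. For example, the canonical densities of the non-linear Schr\"odinger system have quadratic parts $u_1u_2^{(j)}$, and (iii) holds.

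Let $\Phi$ be a reduced irreducible root system, $\fh$ the corresponding complex Cartan subalgebra, and $w$ an automorphism of $\Phi$ of order $d$, not necessarily in the Weyl group. Let $\fh_m$ be the eigenspace of $w$ with eigenvalue $\eps^m$, where $\eps=e^{2\pi i/d}$. The pair $(\Phi,w)$ is \emph{regular} (cf.\ \cite{Sp}) if $\fh_1$ contains a regular element $\Lambda$, that is, one on which no root vanishes. Then all orbits of $w$ in $\Phi$ have $d$ elements, and the number
\begin{equation}\label{eq:eig}
\alpha(\Lambda')/\alpha(\Lambda)^m,\qquad \alpha\in\Phi,\ \Lambda'\in\fh_m,
\end{equation}
depends only on the orbit of $\alpha$. Given regular pairs $(\Phi^i,w_i)$ of orders $d_i$ with regular elements $\Lambda^i\in\fh^i_1$, we put $\Phi=\bigsqcup\Phi^i$, $\fh_m=\bigoplus\fh^i_m$ and $\Lambda=\sum\Lambda^i$.

The Drinfeld--Sokolov construction and its generalizations \cite{DS}, \cite{GHM}, \cite{DF} produce hierarchies from data of this kind. Our main result recovers the data from an arbitrary hierarchy.

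\begin{theorem}\label{th:1}
Let $\F$ be a regular $S$-integrable hierarchy. There exist regular pairs $(\Phi^i,w_i)$, regular elements $\Lambda^i\in\fh_1^i$, and a bijection between $\{1,\dots,\ell\}$ and the set of orbits in $\Phi$, so that
\[
\ell=\sum_i|\Phi^i|/d_i,
\]
with the following property. For every $m\ge1$, the leading matrices of the symmetries of order $m$ are exactly the matrices
\[
T_0\,\diag\big(\alpha(\Lambda')/\alpha(\Lambda)^m\big)\,T_0^{-1},\qquad 0\ne\Lambda'\in\fh_m .
\]
\end{theorem}

We call the collection of pairs $(\Phi^i,w_i)$ the \emph{type} of the hierarchy. It comes from a hidden Lie algebra. Let $\tV$ be obtained from $\V$ by adjoining potentials of the canonical densities.

\begin{theorem}\label{th:2}
Under the same assumptions there is a Lie algebra $\fL=\bigoplus_i\fL^i$ of vector fields on $\tV$ with the following properties.
\begin{enumerate}
\item[(a)] $\fL^i$ is a (twisted) loop algebra: it is a Lie algebra over $\CC((z^{-d_i}))$ which over $\CC((z^{-1}))$ becomes split simple with root system $\Phi^i$.
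\item[(b)] $\fL$ is transitive: no non-zero $1$-form vanishes on it.
\item[(c)] $\fL$ has a Cartan subalgebra $\fH\cong\{\sum_{m\le M}\Lambda_mz^m\mid M\in\ZZ,\ \Lambda_m\in\fh_m\}$ which preserves $\V$ and acts on it by symmetries. Every symmetry is the sum of one of these and a symmetry of order $\le0$.
\end{enumerate}
\end{theorem}

Recall that a matrix pseudodifferential operator is \emph{weakly non-local} \cite{MN} if it is the sum of a differential operator and finitely many terms $fD^{-1}\circ g^T$. We allow the columns $f,g$ to have entries in the field of fractions of $\V$. Such an operator $J$ is a \emph{Poisson structure} if $\{{u_i}_\lambda u_j\}=J_{ji}(\lambda)$ defines a non-local Poisson vertex algebra \cite{DK}. We write $\dagger$ for the adjoint.

\begin{theorem}\label{th:3}
Under the same assumptions there are weakly non-local operators $R$ and $J$, with $J$ invertible and $R$ conjugate to a diagonal operator with entries of positive order, such that:
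\begin{enumerate}
\item[(a)] every symmetry $G$ satisfies the Lax equation $\p_G(R)=[G_*,R]$, and preserves $J$, that is, $\p_G(J)=G_*J+JG_*^\dagger$;
\item[(b)] the operators $R^jJ$, $j\geq0$, are compatible weakly non-local Poisson structures;
\item[(c)] every symmetry coming from $\fH$ is Hamiltonian for each $R^jJ$, with a linear combination of canonical densities as Hamiltonian.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] For each $\ell$ there are only finitely many types.
\item[(b)] A regular $S$-integrable hierarchy has a symmetry of order $2$, $3$ or $5$, unless all $\Phi^i$ are $E_8$ and all $d_i$ are $30$. In that case the least order $>1$ of a symmetry is $7$.
\item[(c)] For $\ell\le2$ the types consisting of one pair are in the following table. Here $m$ is the least order $>1$ of a symmetry, and the last column gives, up to inversion, the ratio of the eigenvalues of its leading matrix.
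\end{enumerate}
\[
\begin{array}{c|c|c|l|c|c}
\ell&\Phi&d&\text{positive orders of symmetries}&m&\text{ratio}\\ \hline
1&A_1&2&\text{odd}&3&\\
1&A_2&6&\text{prime to }6&5&\\ \hline
2&A_1&1&\text{all}&2&-1\\
2&A_2&3&\text{prime to }3&2&-1\\
2&B_2&4&\text{odd}&3&-1/2\\
2&A_3&6&\text{odd}&3&0\\
2&A_4&10&\text{prime to }10&3&-(7+3\sqrt5)/2\\
2&G_2&6&\text{prime to }6&5&-1/9\\
2&D_4&12&\text{prime to }6&5&26+15\sqrt3
\end{array}
\]
\end{corollary}

De Sole, Kac and Wakimoto \cite{DKW} conjectured that the simple Poisson vertex algebras of CFT type are classical $W$-algebras, and proposed a list of the integrable bi-Hamiltonian equations in one unknown. Both conjectures are instances of a general question: must an integrable structure come from a simple Lie algebra? The theorems above answer it for regular $S$-integrable hierarchies in any number of unknowns. No Hamiltonian structure, Lax pair, polynomiality or bound on the order is assumed.

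The symmetry approach has produced complete lists for a fixed small order and a small number of unknowns; see \cite{MSY}, \cite{MS}, \cite{HS}. Results for all orders were obtained by Sanders and Wang \cite{SW} for homogeneous polynomial scalar equations. The closest work to ours is that of Mikhailov, Novikov and Wang \cite{MNW1}, \cite{MNW2}, who study two-component systems by the symbolic method, and in whose lists irrational ratios as in the table appear. We know of no earlier result of this kind for arbitrary $\ell$. We do not classify the hierarchies of a given type up to changes of variables, and we say nothing about hierarchies violating (i), such as the vector non-linear Schr\"odinger hierarchy.

The idea of the proof is to regard the oscillating solutions of the linearized equations as vector fields. These are analogues of the vertex operators of \cite{DJKM}. Their commutators are concentrated on the resonances between waves, whose role in integrability goes back to \cite{ZS}. The Jacobi identity then forces the resonances to form a root system.

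The vertex operators are constructed in Section \ref{sec:2}, and their commutators are computed in Section \ref{sec:3}. Theorems \ref{th:1} and \ref{th:2} are proved in Section \ref{sec:4}, Theorem \ref{th:3} in Section \ref{sec:5}, and Corollary \ref{cor} in Section \ref{sec:6}.

\section{Canonical densities and vertex operators}\label{sec:2}

Let $\fa\supset\F$ be the space of symmetries. Fix a non-degenerate $F\in\F$, let $n\geq 2$ be its order, and put $e_a=e_a(F)$. If two systems commute, then so do the corresponding operators $\p_G-G_*$. For a series in decreasing powers of a variable, $\deg$ is the highest exponent and $\res$ is the coefficient of the power $-1$. The first lemma is essentially contained in \cite{MSY}.

\begin{lemma}\label{lem:diag}
There are a matrix operator $T=D^\Delta T_0(1+O(D^{-1}))$ and scalar operators $L_a=D+\cdots\in\V((D^{-1}))$, $a=1,\dots,\ell$, such that for all $G\in\fa$
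\[
T^{-1}(\p_G-G_*)T=\p_G-\diag(P_{a,G}),\qquad[\p_G-P_{a,G},L_a]=0
\]
with some $P_{a,G}\in\V((D^{-1}))$.
\end{lemma}

\begin{proof}
Conjugation by $D^\Delta T_0$ turns $\p_G-G_*$ into some $\p_G-P_G$. Let $G_1\in\F$ have order $m$, so that $P_{G_1}=eD^m+\cdots$ with $e$ constant and diagonal. Conjugation by $1+SD^{-j}$ adds $[e,S]D^{m-j}+\cdots$ to $P_{G_1}$. Hence we can remove all entries of $P_{G_1}$ in the positions $(a,b)$ with $e_a(G_1)\ne e_b(G_1)$. For $G\in\fa$, the part $Q$ of $P_G$ in these positions then satisfies $\p_{G_1}(Q)=[P_{G_1},Q]$, and the leading term gives $Q=0$. Repeating this inside the blocks, we obtain $T$ by (i).

Fix $a$ and drop it from the notation. For non-degenerate $G_1\in\F$ of order $m$, let $L=(P_{G_1}/e(G_1))^{1/m}=D+\cdots$. Since $[\p_G-P_G,P_{G_1}]=\p_{G_1}(P_G)$, we have
\begin{equation}\label{eq:approx}
\ord[\p_G-P_G,L]\le\ord P_G-m+1,\qquad G\in\fa .
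\end{equation}
Add to $L$ a series in $L^{-1}$ with constant coefficients, so that all its coefficients but the first vanish at a fixed point. This preserves \eqref{eq:approx}. If two such normalized operators differ by $fD^j+\cdots$ with $f\ne0$, then $Df\ne0$, so the commutator of $\p_F-P_F$ with their difference has order $j+n-1$. By \eqref{eq:approx} the normalized operators converge as $m\to\infty$, and the limit has the required property.
\end{proof}

Identify $\V((D^{-1}))$ with $\V((k^{-1}))$ by $fL_a^j\mapsto fk^j$. Let $\rho_a(k)=k+\cdots$ and $\sigma_{a,G}(k)$ be the images of $D$ and $P_{a,G}$. The maps $Q\mapsto DQ$ and $Q\mapsto\p_G(Q)+QP_{a,G}$ commute with right multiplication by $L_a$, so they become $D+\rho_a$ and $\p_G+\sigma_{a,G}$. Hence, for $G\in\fa$ and $G_1\in\F$,
\begin{equation}\label{eq:cons}
\sigma_{a,G}=P_{a,G}(D+\rho_a)1,\qquad
\p_G\rho_a=D\sigma_{a,G},\qquad
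\p_G\sigma_{a,G_1}=\p_{G_1}\sigma_{a,G}.
\end{equation}
The coefficients of the $\rho_a$ are the \emph{canonical densities}, in the form used in \cite{CLL}, \cite{MS}.

Choose canonical densities $h_\nu$ whose variational derivatives $\xi_\nu$ form a basis of the span of the variational derivatives of all canonical densities. Define $\tV$ like $\V$, with additional coordinates $v_\nu\in\CC$. Put $Dv_\nu=h_\nu$, and let $\p_Gv_\nu$ be the corresponding coefficient of $\sigma_{a,G}$. Then $\p_{Du}=D$. The letters $h,\xi,v$ will denote finite linear combinations of the $h_\nu,\xi_\nu,v_\nu$ with the same constant coefficients.

Let $\ft$ be the space of vector fields
\[
Z=\p_G+\sum_\nu c_\nu\,\p/\p v_\nu,\qquad G\in\fa,\ c_\nu\in\CC ,
\]
where the sum may be infinite, and put $Z_*=G_*$. By \eqref{eq:cons} these fields commute with $D$ and with $\p_{G_1}$ for $G_1\in\F$.

Let $\K$ be the field of fractions of $\tV$, and let $\Omega$ be the $\K$-space of $1$-forms, with basis $du_i^{(j)},dv_\nu$. Define a $\K$-linear map $\theta\mapsto\theta_*$ from $\Omega$ to rows of pseudodifferential operators, by sending $du_i^{(j)}$ to $(u_i^{(j)})_*$ and $dv_\nu$ to $D^{-1}(h_\nu)_*$. We write $f_*=(df)_*$, so that $(Df)_*=D\circ f_*$ for all $f\in\tV$.

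\begin{lemma}\label{lem:inj}
(a) The map $\theta\mapsto\theta_*$ is injective.

(b) If $f\in\tV$ and $q(D)f\in\CC$ for a non-zero polynomial $q$ over $\CC$, then $f\in\CC$.
\end{lemma}

\begin{proof}
Let $c_\nu$ be the coefficient of $dv_\nu$ in $\theta$. The negative part of $\theta_*$ is $\sum c_\nu D^{-1}\circ\xi_\nu^T$. If it vanishes, then $\sum c_\nu D^j\xi_\nu=0$ for all $j\ge0$. As the $\xi_\nu$ are independent over the constants, the Wronskian criterion gives $c_\nu=0$, and (a) follows. In (b) we have $q(D)\circ f_*=0$, hence $df=0$.
\end{proof}

The kernel of $\delta/\delta u$ on $\V$ is $D\V+\CC$ \cite{BDK}. So $\rho_a$ is the sum of a constant series $k+\cdots$ and of $Dp_a$, where $p_a$ is a power series in $k^{-1}$ with coefficients in $\V+\sum\CC v_\nu$. Take the constant series as a new variable $k$, so that $\rho_a=k+Dp_a$. Modulo $\V$, the coefficients of all the $p_a$ span $\sum\CC v_\nu$.

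For $Z\in\ft$ with $Zu=G$, the series
\[
\omega_{a,Z}(k)=\sigma_{a,G}(k)-Zp_a(k)
\]
is killed by $D$, so it has constant coefficients. We have $\omega_{a,D}=k$. For $G\in\F$ of order $m$ we have $\omega_{a,G}:=\omega_{a,\p_G}=e_a(G)k^m+\cdots$.

Let $W$ be the product of $T$ and the diagonal operator with symbols $e^{p_a(k)}$, and let $\omega_Z(D)=\diag(\omega_{a,Z}(D))$. The first formula in \eqref{eq:cons} gives
\begin{equation}\label{eq:dress}
(Z-Z_*)\circ W=W\circ(Z-\omega_Z(D)),\qquad Z\in\ft .
\end{equation}
The symbol of the $a$-th column of $W$ has the form $\psi_a(k)=k^\Delta(t_a+O(k^{-1}))$, where $t_1,\dots,t_\ell$ is a basis of $\tV^\ell$. Define the \emph{vertex operators}
\[
X_a(k):\tV\to\tV((k^{-1})),\qquad X_a(k)f=f_*(D+k)\psi_a(k).
\]
Their coefficients are vector fields, and
\begin{equation}\label{eq:weight}
[X_a(k),Z]=\omega_{a,Z}(k)X_a(k),\qquad Z\in\ft .
\end{equation}
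Indeed, this is clear for $Z=D$. In general the difference $Y$ of the two sides kills $u$ by \eqref{eq:dress}, and satisfies $YD=(D+k)Y$. Hence it kills $\V$, and it kills the $v_\nu$ because $D+k$ is injective.

From now on we assume (iii). It implies that, for each $a$, the degree of $X_a(k)\xi$ is unbounded as $h$ varies.

\begin{lemma}\label{lem:inv}
There is an involution $a\mapsto\bar a$ such that $\omega_{\bar a,Z}(-k)=-\omega_{a,Z}(k)$ for all $Z\in\ft$.
\end{lemma}

\begin{proof}
Write $\equiv$ for equality modulo operators whose order is bounded independently of $h$. Since $h$ is conserved, $Z\xi+Z_*^\dagger\xi=0$. Linearizing, we get $Z(\xi_*)+\xi_*Z_*+Z_*^\dagger\xi_*\equiv0$. By \eqref{eq:dress}, the $(b,a)$ entry $S=\sum S_jD^j$ of $W^\dagger\xi_*W$ satisfies
\begin{equation}\label{eq:S}
Z(S)+S\,\omega_{a,Z}(D)+\omega_{b,Z}(-D)\,S\equiv0 .
\end{equation}
Given $a$, choose $b$ so that the order of $S$ is unbounded.

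First take $Z=\p_F$. The leading term gives $e_a+(-1)^ne_b=0$. Suppose that $j$ exceeds a fixed bound and that $S_i\in\CC$ for all $i>j$. Then the coefficient of $D^{j+n-1}$ gives $(D+c)S_j\in\CC$ for a constant $c$, so $S_j\in\CC$ by Lemma \ref{lem:inj}. Thus $S$ is congruent to an operator with constant coefficients.

Now \eqref{eq:S} gives $\omega_{a,Z}(k)+\omega_{b,Z}(-k)=0$ for every $Z$. By (i) this property determines $b$, and it is symmetric in $a$ and $b$.
\end{proof}

\section{Commutators of vertex operators}\label{sec:3}

Fix $a,b$ and put
\[
X_1=X_a(k_1),\quad X_2=X_b(k_2),\quad s=k_1+k_2,\quad
\omega^{12}_Z=\omega_{a,Z}(k_1)+\omega_{b,Z}(k_2).
\]
Let $\Q$ be the ring of formal sums $\sum_{j\le j_0}C_j$, where $C_j\in\tV\otimes\CC(k_1,k_2)$ is homogeneous of degree $j$ in $k_1,k_2$. A pseudodifferential operator $P$ acts on $\Q$ as $P(D+s)$.

Let $l,l'$ be independent linear forms in $k_1,k_2$. The \emph{polar part} of an element of $\Q$ along $l=0$ is its class modulo the elements all of whose components are regular on this line. Put $x=1/l$ and $y=l/l'$. Expanding the components along $l=0$ embeds $\Q$ in $\tV((y))((x))$. We call an element \emph{tame} along the line if its expansion lies in
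\[
\I=\tV[[x,y]][x^{-1},y^{-1}],
\]
that is, if the powers of $l'$ in it are bounded above.

\begin{lemma}\label{lem:B}
For $f\in\V+\sum\CC v_\nu$ there is $B(f)\in\Q$, tame along $k_1=0$, $k_2=0$ and $s=0$, whose expansions along $k_1=0$ and $k_2=0$ are $X_1X_2f$ and $X_2X_1f$ respectively. It satisfies
\begin{equation}\label{eq:BZ}
B(Zf)=(Z+\omega_Z^{12})B(f),\qquad Z\in\ft .
\end{equation}
For $f\in\V$, the element $B(f)-f_*(D+s)B(u)$ has poles only on $k_1k_2=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:weight}, $X_1X_2Z=(Z+\omega^{12}_Z)X_1X_2$. For $f\in\V$ the chain rule gives
\[
X_1X_2f=f_*(D+s)\Psi+f^{[2]},\qquad\Psi=X_1X_2u .
\]
Here $f^{[2]}\in\Q$ is the second differential of $f$ evaluated on $X_1$ and $X_2$, and its components are Laurent polynomials. In particular,
\begin{equation}\label{eq:two}
\big(\p_F+\omega_F^{12}-F_*(D+s)\big)\Psi=F^{[2]}.
\end{equation}
Conjugation by $W(D+s)$ makes the operator on the left diagonal, with entries
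\begin{equation}\label{eq:op}
\p_F+\omega_F^{12}-\omega_{c,F}(s+D),\qquad c=1,\dots,\ell .
\end{equation}
The leading form $e_ak_1^n+e_bk_2^n-e_cs^n$ of \eqref{eq:op} is non-zero. Hence \eqref{eq:two} has a unique solution $B(u)\in\Q^\ell$.

Let $l$ be one of $k_1,k_2,s$. The leading form vanishes at most to first order on $l=0$. After division by $l'^n$, all lower terms of \eqref{eq:op} are divisible by $xy$. Therefore \eqref{eq:op} is a monomial in $x,y$ times a power series in $x,y$ over $\CC[D,\p_F]$ whose constant term lies in $\CC^\times$. It is thus bijective on each of $\I$, $\tV((y))((x))$ and $\tV((x))((y))$, and so is $W(D+s)$.

Since $F^{[2]}\in\I^\ell$, the solutions of \eqref{eq:two} in these three spaces coincide. So $B(u)$ is tame. For $l=k_1$ the third space is $\tV((k_1^{-1}))((k_2^{-1}))$, where the solution is $X_1X_2u$. For $l=k_2$ it is $X_2X_1u$.

Put $B(f)=f_*(D+s)B(u)+f^{[2]}$ for $f\in\V$, and $B(v)=(D+s)^{-1}B(h)$. These have the required expansions, and \eqref{eq:BZ} holds because expansion is injective.
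\end{proof}

\begin{lemma}\label{lem:res}
Let $\zeta\ne0,-1$, and let $r_c$ be the polar part of the $c$-th entry of $W(D+s)^{-1}B(u)$ along $k_2=\zeta k_1$. Then $r_c$ has constant coefficients, and it vanishes for all but finitely many $\zeta$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:B} and \eqref{eq:dress},
\begin{equation}\label{eq:hom}
\big(Z+\omega_Z^{12}-\omega_{c,Z}(s+D)\big)r_c=0,\qquad Z\in\ft .
\end{equation}
Assume $r_c\ne0$. The leading term gives
\[
e_a(G)+e_b(G)\zeta^m=e_c(G)(1+\zeta)^m
\]
for every $G\in\F$, where $m$ is the order of $G$. Already $G=F$ leaves finitely many $\zeta$.

Choose non-degenerate $G_1,G_2\in\F$ of orders $2<m_1<m_2$. Put
\[
z=1/k_1,\qquad k_2=\zeta k_1\exp p,\qquad \delta=zD,\qquad\tau_i=z^{m_i}\p_{G_i}.
\]
The polar parts form the space $\big(\tV\otimes\CC((p))/\CC[[p]]\big)((z))$, which is a module over $\CC[[p,\delta,z,\tau_1,\tau_2]]$. Equation \eqref{eq:hom} for $G_i$, multiplied by $z^{m_i}$, says that a certain power series $\Theta_i$ kills $r_c$.

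Define $q$ by $z(s+D)=(1+\zeta)\exp q$. Then $p,q$ are coordinates in the $(p,\delta)$-plane. For $z=\tau_1=\tau_2=0$ the equation $\Theta_i=0$ becomes
\[
\exp(m_iq)-1=\varrho_i\big(\exp(m_ip)-1\big),\qquad
\varrho_i=\frac{e_b(G_i)\zeta^{m_i}}{e_c(G_i)(1+\zeta)^{m_i}}\ne0,1 .
\]
This is the smooth curve
\[
q=\varrho_ip+\tfrac12m_i\varrho_i(1-\varrho_i)p^2+\cdots .
\]
Since $m_1\ne m_2$, the two curves meet with multiplicity at most $2$. By the preparation theorem, the quotient of the power series ring by $(\Theta_1,\Theta_2)$ is generated by two elements over $\CC[[z,\tau_1,\tau_2]]$. Hence $r_c$ is killed by some $\delta^2+g_1\delta+g_0$ with $g_0,g_1\in\CC[[z,\tau_1,\tau_2]]$.

As $\tau_i=O(z^3)$, this operator equals $z^j\pi(D)+O(z^{j+1})$, where $j\le2$ and $\pi$ is a non-zero polynomial over $\CC$. By Lemma \ref{lem:inj}(b) it is injective on polar parts with coefficients in $\tV/\CC$.
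\end{proof}

It follows that the polar part of $B(f)$ along $k_2=\zeta k_1$ is $\sum_cr_c\,X_c(s)f$, and that
\begin{equation}\label{eq:reson}
\big(\omega_Z^{12}-\omega_{c,Z}(s)\big)r_c=0,\qquad Z\in\ft .
\end{equation}
For $Z=\p_F$ the first factor is a unit times a Weierstrass polynomial in $k_2/s-\zeta/(1+\zeta)$ over $\CC[[s^{-1}]]$. So $r_c$ is represented by a rational function of $k_2$ over $\CC((s^{-1}))$ with this denominator. Its poles are Puiseux series $\kappa=\zeta s/(1+\zeta)+\cdots$. By \eqref{eq:reson}, each pole satisfies
\begin{equation}\label{eq:add}
\omega_{a,Z}(s-\kappa)+\omega_{b,Z}(\kappa)=\omega_{c,Z}(s),\qquad Z\in\ft .
\end{equation}

\begin{lemma}\label{lem:zero}
If $b\ne\bar a$, then $B(f)$ is regular along $s=0$. If $b=\bar a$, its polar part is $s^{-1}H_a(k_1)f$, where $H_a(k):\tV\to\tV((k^{-1}))$ has all its coefficients in $\ft$.
\end{lemma}

\begin{proof}
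Put $k=k_1$. Polar parts of tame elements lie in $\big(\tV((s^{-1}))/\tV[s]\big)((k^{-1}))$. Suppose that a column $\eta$ of such polar parts satisfies
\begin{equation}\label{eq:small}
\deg_k(\omega_G^{12}\eta)\le\deg_k\eta\quad\text{for all }G\in\F .
\end{equation}
Let $m$ denote the order of $G$. If $b\ne\bar a$, then by (i) and Lemma \ref{lem:inv} some $\omega_G^{12}$ begins with a non-zero constant times $k^m$, so $\eta=0$. If $b=\bar a$, then
\[
\omega_G^{12}=\omega_{a,G}(k)-\omega_{a,G}(k-s)=sk^{m-1}\big(me_a(G)+O(k^{-1})\big).
\]
Hence $\deg_k(s\eta)\le\deg_k\eta-m+1$ for non-degenerate $G$, and (ii) gives $s\eta=0$.

By Lemma \ref{lem:B}, the polar part of $B(u)$ is killed by $Z+\omega_Z^{12}-Z_*(D+s)$, so it satisfies \eqref{eq:small}. It therefore equals $K(k)/s$, where $K=0$ if $b\ne\bar a$, and $(Z-Z_*)K=0$ for all $Z\in\ft$. Taking $Z=\p/\p v_\nu$ and $Z=\p_G$, we see that the coefficients of $K$ lie in $\fa$. For $f\in\V$ the polar part of $B(f)$ is then $\p_Kf/s$.

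Now let $\eta$ be the polar part of $B(v_\nu)-\p_Kv_\nu/s$. By \eqref{eq:BZ} it is killed by $Z+\omega_Z^{12}$ for $Z=D$ and for $Z=\p_G$, $G\in\F$, because these fields commute with $\p_K$. Thus \eqref{eq:small} holds again. So $\eta=c_\nu(k)/s$, with $c_\nu=0$ if $b\neq\bar a$, and the equation for $Z=D$ shows that $c_\nu\in\CC((k^{-1}))$. Put $H_a(k)=\p_{K(k)}+\sum c_\nu(k)\,\p/\p v_\nu$.
\end{proof}

Let $E=\CC((k^{-1}))^\ell$ with the componentwise product, and regard $\omega_Z$ as an element of $E$. For $f\in E$ put
\[
\bar f_a(k)=f_{\bar a}(-k),\qquad X(f)=\sum_a\res f_aX_a,\qquad H(f)=\sum_a\res f_aH_a\in\ft .
\]

Let $\KK$ be the field of Puiseux series in $z^{-1}$. A \emph{root of colour $a$} is a pair $\alpha=(a,\kappa)$ with $\kappa\in\KK$ and $\deg\kappa=1$. We write $f_\alpha=f_a(\kappa)$ for $f\in E$, and we identify $\alpha$ with the linear map
\[
\ft\to\KK,\qquad\alpha(Z)=-\omega_{a,Z}(\kappa).
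\]
Different roots give different maps, by (i) and since $\alpha(D)=-\kappa$. Let $\Sigma$ be the set of roots. By Lemma \ref{lem:inv}, $-\alpha=(\bar a,-\kappa)$ is a root.

Let $\Gamma$ be the group of automorphisms of $\KK$ given by substitutions $z\mapsto\kappa$, $\deg\kappa=1$, with a compatible choice of the radicals of $\kappa$. It acts on $\Sigma$, and its orbits are the sets of roots of one colour.

\begin{proposition}\label{prop:comm}
For $f,g\in E$ and $Z\in\ft$ we have
\[
[Z,X(f)]=-X(\omega_Zf),\qquad[X(f),X(g)]=X(N(f,g))+H(f\bar g).
\]
Here $N:E\times E\to E$ has the form
\begin{equation}\label{eq:N}
N(f,g)_\gamma=\sum_{\alpha+\beta=\gamma}N_{\alpha\beta}(f_\alpha,g_\beta),\qquad\gamma\in\Sigma,
\end{equation}
where the sum has finitely many non-zero terms and the $N_{\alpha\beta}$ are bidifferential operators on $(\KK,d/dz)$.
\end{proposition}

\begin{proof}
The first formula is \eqref{eq:weight}. For the second we may assume that $f_a$ and $g_b$ are the only non-zero components. Let $\varphi$ be a coordinate, and let $C$ be the component of degree $-2$ of $f_a(k_1)g_b(k_2)B(\varphi)$. By Lemma \ref{lem:B}, $[X(f),X(g)]\varphi$ is the difference of the coefficients of $k_1^{-1}k_2^{-1}$ in the two expansions of $C$. By the residue theorem, it is the sum of the residues of the form
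\[
C\,(k_1dk_2-k_2dk_1)=C\,(s\,dk_2-k_2ds)
\]
at the points of the projective line with $k_1k_2\ne0$.

By Lemma \ref{lem:zero}, the point $s=0$ contributes $H(f\bar g)\varphi$. The other points contribute $X(N(f,g))\varphi$, where
\[
N(f,g)_c(s)=\sum_\zeta\sum_\kappa\Res_{k_2=\kappa}\,f_a(s-k_2)\,g_b(k_2)\,r_c\,dk_2 .
\]
Here we used that the residue at $\zeta$, taken term by term in $s^{-1}$, is the sum of the residues at the poles $\kappa$ of $r_c$. This follows from Weierstrass division. Together with \eqref{eq:add} we obtain \eqref{eq:N} for $\gamma=(c,z)$, and the action of $\Gamma$ gives it for all $\gamma$.
\end{proof}

\begin{lemma}\label{lem:nondeg}
(a) There is a constant $C$, independent of $h$, such that
\[
\deg X_a(k)\xi\le C+\max(0,\deg H_a(k)v).
\]
In particular, for each $a$ the degree of $H_a(k)v$ is unbounded.

(b) The map $f\mapsto\omega_{H(f)}$ is continuous, and is non-zero on each of the $\ell$ factors of $E$.

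(c) If $X(f)\in\ft$, then $f=0$.
\end{lemma}

\begin{proof}
(a) Write $h_*=\xi^T+D\circ A_h$, where $A_h$ is a row of differential operators. Then
\[
X_2v=A_h(D+k_2)\psi_b(k_2)+(D+k_2)^{-1}\big(\xi^T\psi_b(k_2)\big).
\]
Applying $X_1$, we find that $B(v)-A_h(D+s)B(u)$ has the same polar part along $s=0$ as
\[
U=(D+s)^{-1}\big(\xi^TB(u)+\psi_b(k_2)^TX_1\xi\big).
\]
This polar part is $(H_a(k_1)v-A_hK(k_1))/s$ if $b=\bar a$, and is zero otherwise. Note that $\deg A_hK\le\deg K$.

Let $k^\Delta X_a(k)\xi=yk^j+\cdots$ with $y\ne0$, and let $j$ exceed the degrees of $K$ and of all the $B(u)$. The leading component of $U$ then has residue $k_1^j\,t_b^T(-1)^\Delta y$. This is non-zero for some $b$, which must be $\bar a$. Hence $\deg H_a(k)v=j$.

(b) If $\deg f$ is low enough, $H(f)$ kills $\V$, so $\omega_{b,H(f)}=-H(f)p_b$ for all $b$. This gives continuity. For such $f$ it also shows that $\omega_{H(f)}=0$ only if $H(f)=0$, and we apply (a).

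(c) By \eqref{eq:weight}, $\ker X$ is stable under multiplication by $k$. So for $f\in\ker X$ the column $\sum f_a\psi_a$ is polynomial in $k$. Hence $\ker X$ has no non-zero elements of very low degree.

Let $X(f)=0$. Then $X(N(f,g))=-H(f\bar g)$ commutes with $D$, so $kN(f,g)\in\ker X$. For all $g$ of sufficiently low degree we get $N(f,g)=0$, and thus $H(f\bar g)=0$. By (a), $f=0$. Finally, $X(f)\in\ft$ implies $X(kf)=[X(f),D]=0$.
\end{proof}

\section{Proof of Theorems \ref{th:1} and \ref{th:2}}\label{sec:4}

By Lemma \ref{lem:nondeg}(c), the skewsymmetry and the Jacobi identity for vector fields split into their components in $X(E)$ and in $\ft$. Thus $N$ is skewsymmetric, and for $f,g,y\in E$ and $\gamma\in\Sigma$ we have
\begin{gather}
N(N(f,g),y)_\gamma+\gamma\big(H(f\bar g)\big)y_\gamma+\cycl=0,\label{eq:J1}\\
H(f+\bar f)=0,\qquad H\big(N(f,g)\bar y+\cycl\big)=0.\label{eq:J2}
\end{gather}
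Here ``cycl'' stands for the cyclic permutations of $f,g,y$ in all the preceding terms.

By Hermite interpolation, the maps $f\mapsto(d/dz)^jf_\alpha$, for $j\ge0$ and $\alpha\in\Sigma$, are linearly independent over $\KK$. Hence a multilinear identity between differential expressions in the $f_\alpha,g_\beta,\dots$ holds separately for each choice of the roots.

\begin{lemma}\label{lem:M}
For each $\gamma\in\Sigma$ there are differential operators $M_{\alpha\gamma}$ on $\KK$, zero for almost all $\alpha$, such that $\gamma(H(f))=\sum_\alpha M_{\alpha\gamma}(f_\alpha)$.
\end{lemma}

\begin{proof}
Restrict \eqref{eq:J1} to Laurent polynomials, and extend it $\KK$-trilinearly to $\KK[k^{\pm1}]^\ell$. The terms with $N$ involve only finite jets at finitely many roots. Let $I$ be the ideal of elements which vanish to a high order at these roots and at $\gamma$. Taking $f,g\in I$ and $y=1$, we get $\gamma(H(f\bar g))=0$. So the functional $\gamma\circ H$ kills the ideal $I\bar I$, and hence depends only on finite jets at finitely many roots. The formula extends to $E$ by Lemma \ref{lem:nondeg}(b).
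\end{proof}

By uniqueness, the $M_{\alpha\gamma}$ are $\Gamma$-equivariant and $M_{-\alpha,\gamma}=-M_{\alpha\gamma}$. Also, $\gamma\mapsto M_{\alpha\gamma}$ extends linearly to the span of $\Sigma$. We call a (bi)differential operator \emph{scalar} if it involves no derivatives, and identify it with an element of $\KK$.

\begin{lemma}\label{lem:sl2}
All $M_{\alpha\beta}$ and $N_{\alpha\beta}$ are scalar. We have $M_{\alpha\alpha}\ne0$ and $2\alpha\notin\Sigma$, and $N_{\alpha\beta}\ne0$ whenever $\alpha+\beta\in\Sigma$. The number
$\langle\beta,\alpha^\vee\rangle=2M_{\alpha\beta}/M_{\alpha\alpha}$
is an integer, and $s_\alpha\beta=\beta-\langle\beta,\alpha^\vee\rangle\alpha$ is a root.
\end{lemma}

\begin{proof}
Fix $\alpha$. For $f,g\in\KK$ consider the differential operators
\[
U_\beta(f)=N_{\alpha\beta}(f,\cdot),\qquad V_\beta(g)=N_{-\alpha,\beta+\alpha}(g,\cdot),
\]
taken to be zero unless $\beta$ and $\beta+\alpha$ are roots. The component $(\alpha,-\alpha,\beta)$ of \eqref{eq:J1} reads
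\begin{align}
U_{\beta-\alpha}(f)V_{\beta-\alpha}(g)&=V_\beta(g)U_\beta(f)+M_{\alpha\beta}(fg)&&(\beta\ne\pm\alpha),\label{eq:s1}\\
M_{\alpha\alpha}(gy)f&=V_\alpha(g)U_\alpha(f)y+M_{\alpha\alpha}(fg)y&&(\beta=\alpha).\label{eq:s2}
\end{align}

We use the following observation. \emph{Suppose that $U(f)V(g)$ is multiplication by $M(fg)$, where $M$ is a differential operator. Then $M$ is scalar and $V(g)U(f)=Mfg$. If $M\ne0$, then $U$ and $V$ are non-zero scalars.} Indeed, differential operators form a domain in which orders add. If $M=0$, then $U=0$ or $V=0$. Otherwise $U(f)$ and $V(g)$ are multiplication operators. Their symbols with respect to $f$ and $g$ satisfy $U(x_1)V(x_2)=M(x_1+x_2)$, so all three polynomials are constant.

Only finitely many $\beta+j\alpha$, $j\in\ZZ$, are roots. Indeed, let $\alpha=(a,\zeta_1z+\cdots)$ and $\beta=(b,\zeta_2z+\cdots)$. If $\beta+j\alpha$ is a root of colour $c$, evaluation at $D$ and $\p_F$ gives
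\[
e_b\zeta_2^n+je_a\zeta_1^n=e_c(\zeta_2+j\zeta_1)^n ,
\]
an equation of degree $n$ in $j$.

Let $\beta-p\alpha,\dots,\beta+q\alpha$ be a maximal string of consecutive roots which does not contain $\pm\alpha$. Descend from its top, using \eqref{eq:s1} and the observation. We find that all $M_{\alpha,\beta+j\alpha}$ are scalar, and that
\[
U_\beta(f)V_\beta(g)=fg\sum_{j=1}^qM_{\alpha,\beta+j\alpha},\qquad
\sum_{j=-p}^qM_{\alpha,\beta+j\alpha}=0 .
\]
By linearity this means that
\begin{equation}\label{eq:string}
2M_{\alpha\beta}=(p-q)M_{\alpha\alpha},\qquad
U_\beta(f)V_\beta(g)=\tfrac12q(p+1)M_{\alpha\alpha}(fg).
\end{equation}

The string through $\alpha$ is $\alpha,\dots,q\alpha$ for some $q\ge1$. The same descent gives $V_\alpha(g)U_\alpha(f)=cfg$, with the scalar $c=\sum_{j=2}^qjM_{\alpha\alpha}$. Putting $y=f$ in \eqref{eq:s2}, we get $c=0$. Putting $f=g=1$, we then see that $M_{\alpha\alpha}$ is scalar.

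If $M_{\alpha\alpha}=0$, then $M_{\alpha\beta}=0$ for all $\beta$. By equivariance the same holds for all roots of the colour of $\alpha$, contrary to Lemma \ref{lem:nondeg}(b). Hence $M_{\alpha\alpha}\ne0$, and $c=0$ gives $2\alpha\notin\Sigma$. The remaining claims follow from \eqref{eq:string} and the observation.
\end{proof}

Call $\alpha$ and $\beta$ \emph{adjacent} if $\langle\beta,\alpha^\vee\rangle\ne0$. This relation is symmetric. Indeed, if $\langle\beta,\alpha^\vee\rangle=0\neq\langle\alpha,\beta^\vee\rangle$, the powers of $-s_\alpha s_\beta$ applied to $\alpha$ give infinitely many roots $\alpha+j\beta$.

\begin{lemma}\label{lem:root}
Every connected component of $\Sigma$ is a finite, reduced, irreducible root system. If $\alpha+\beta=\gamma$ in $\Sigma$, these three roots lie in one component.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:M}, each root is adjacent to finitely many others. If $\alpha,\beta,\gamma,\delta$ were a shortest path from $\alpha$ to $\delta$, then $s_\beta\gamma$ would be adjacent to both $\alpha$ and $\delta$, a contradiction. So each component has diameter at most $2$, and hence is finite. The axioms of a reduced root system hold by Lemma \ref{lem:sl2}. The last claim holds because a root pairs to zero with the coroots of the other components.
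\end{proof}

\begin{lemma}\label{lem:mono}
Every $\Gamma$-orbit of components contains a component $\Phi$ with the following properties. Its roots take values in $\CC((z^{-1}))$. For some $d$, the substitution $z\mapsto\eps z$, $\eps=e^{2\pi i/d}$, induces an automorphism of $\Phi$ of order $d$, whose orbits are the sets of roots of $\Phi$ of one colour.
\end{lemma}

\begin{proof}
Take $\Phi$ containing a root $(a,z)$. The compositum of the fields $\CC((\kappa^{-1}))$, over all $(b,\kappa)\in\Phi$, is $\KK_\Phi=\CC((z^{-1/j}))$ for some $j$. The stabilizer of $\Phi$ in $\Gamma$ induces a group $C$ of automorphisms of $\KK_\Phi$. This group acts faithfully on $\Phi$, so it is finite, and therefore cyclic. Since $\Gamma$ permutes the components, the orbits of $C$ are the sets of roots of $\Phi$ of one colour.

The stabilizer of $(b,\kappa)$ in $C$ is the Galois group of $\KK_\Phi$ over $\CC((\kappa^{-1}))$, which has order $j$. A cyclic group has at most one subgroup of each order, so this subgroup fixes every root of $\Phi$. Hence $j=1$. Finally, a change of the variable $z$ makes the action of the finite group $C$ linear.
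\end{proof}

Choose such components $\Phi^i$, one in each $\Gamma$-orbit. Put $\fh^i=\mathrm{Hom}(\ZZ\Phi^i,\CC)$, and let $w_i$ be the transpose of the automorphism in Lemma \ref{lem:mono}. The colours correspond bijectively to the orbits in $\Phi=\bigsqcup\Phi^i$.

Each $Z\in\ft$ defines a series $Z(z)$ by the rule $\alpha(Z(z))=\alpha(Z)$ for $\alpha\in\Phi$. By equivariance,
\begin{equation}\label{eq:series}
Z(z)=\sum_{m\le M}\Lambda_mz^m,\qquad\Lambda_m\in\fh_m .
\end{equation}
Since $\alpha(-D)$ has degree exactly $1$ for every $\alpha$, the series of $-D$ begins with $\Lambda z$, where $\Lambda\in\fh_1$ is regular. Thus the pairs $(\Phi^i,w_i)$ are regular.

\begin{proof}[Proof of Theorems \ref{th:1} and \ref{th:2}]
Let $\FF\subset E$ consist of the $f$ for which $f_\alpha$ depends only on the component of $\alpha$. Then $\FF=\prod\FF_i$ with $\FF_i=\CC((z^{-d_i}))$. The map $f\mapsto(f_\alpha)_{\alpha\in\Phi^i}$ identifies the extension of scalars of $\FF_iE$ to $\CC((z^{-1}))$ with $\CC((z^{-1}))^{\Phi^i}$. By Lemmas \ref{lem:sl2} and \ref{lem:root}, the expressions $N(f,g)$, $f\bar g$ and $\omega_{H(f)}$ are $\FF$-linear in each argument.

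Let $\fH$ be the quotient of $E$ by the span of the two kinds of arguments of $H$ in \eqref{eq:J2}. This span is an $\FF$-submodule. Define a bracket on $\fL=E\oplus\fH$ by the formulas of Proposition \ref{prop:comm} and by $[\fH,\fH]=0$. The Jacobi identity follows from \eqref{eq:J1}, the definition of $\fH$, and the identities
\[
N(\omega_Zf,g)+N(f,\omega_Zg)=\omega_ZN(f,g),\qquad\bar\omega_Z=-\omega_Z .
\]
These identities also show that $H(f\bar g)=[X(f),X(g)]-X(N(f,g))$ commutes with $\ft$. Hence $X\oplus H$ is a homomorphism from $\fL$ to the vector fields.

Over $\CC((z^{-1}))$, the algebra $\fL^i=\FF_i\fL$ is spanned by independent elements $\mathsf x_\alpha$ and by the elements $\mathsf h_\alpha=[\mathsf x_\alpha,\mathsf x_{-\alpha}]$, $\alpha\in\Phi^i$. They satisfy
\[
[\mathsf h_\alpha,\mathsf x_\beta]=M_{\alpha\beta}\mathsf x_\beta,\qquad
[\mathsf x_\alpha,\mathsf x_\beta]=N_{\alpha\beta}\mathsf x_{\alpha+\beta}\quad(\beta\neq-\alpha),
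\]
the last bracket being zero if $\alpha+\beta$ is not a root. By the relations of $\fH$, $\mathsf h_{\alpha+\beta}$ lies in the span of $\mathsf h_\alpha$ and $\mathsf h_\beta$. So the $\mathsf h_\alpha$ for simple $\alpha$ span all the others. They act independently, because the Cartan matrix is invertible.

Consequently a non-zero ideal contains some $\mathsf x_\alpha$, and then all of them, since $\Phi^i$ is connected. Thus the algebra is split simple with root system $\Phi^i$. Comparing dimensions over the $\FF_i$, we see that $f\mapsto H(f)(z)$ is a bijection from $\fH$ onto the space of all series \eqref{eq:series}. Together with Lemma \ref{lem:nondeg}(c), this shows that $\fL$ acts faithfully, and proves Theorem \ref{th:2}(a). Part (b) follows from Lemma \ref{lem:inj}(a), since the $\theta(X_a(k))$ are the symbols of the entries of $\theta_*W$.

For $Z\in\ft$ with $Zu=G$, formula \eqref{eq:dress} reads
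\[
G_*=W\omega_Z(D)W^{-1}+Z(W)W^{-1}.
\]
The operator $D^{-\Delta}W$ has order $0$, and its leading coefficient is $T_0$ times an invertible diagonal matrix. Hence $G$ has order $m\ge1$ if and only if $\omega_Z$ has degree $m$. In that case $T_0^{-1}A_GT_0$ is the coefficient of $k^m$ in $\diag(\omega_{a,Z})$.

For $\alpha=(a,\kappa)\in\Phi$ we have $\kappa=\alpha(\Lambda)z+\cdots$ and $\omega_{a,Z}(\kappa)=\alpha(-Z(z))$. So if $-Z(z)=\Lambda'z^m+\cdots$, the entries of this coefficient are the numbers \eqref{eq:eig}. Every series \eqref{eq:series} comes from $\fH$, so Theorem \ref{th:1} and Theorem \ref{th:2}(c) follow.
\end{proof}

\section{Proof of Theorem \ref{th:3}}\label{sec:5}

Let $V$ be a finite-dimensional space over a field $\K((t))$. A \emph{ball} in $V$ is the $\K[[t]]$-span of a basis. A $\K$-subspace $M\subset V$ is a \emph{lattice} if the map $M\to V/\B$ has finite-dimensional kernel and cokernel for one, and hence every, ball $\B$. The annihilator of a lattice in the continuous dual is a lattice, and the double annihilator is the original one. A lattice which is stable under $t^{-1}$ is the $\K[t^{-1}]$-span of a basis of $V$.

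Let $\FF_\K$ and $\fL_\K$ be obtained from $\FF$ and $\fL$ by allowing series with coefficients in $\K$. Each $1$-form is a continuous functional on $\fL_\K$. So $\Omega\subset\fL_\K^*$, by Theorem \ref{th:2}(b).

Fix a large $j$. Let $\B\subset\fL^*_\K$ be the open bounded subspace of functionals $\theta$ for which all $\theta(X_a(k))$ and $\theta(H_a(k))$ have degree at most $j$. It is commensurable with a ball. With $A_h$ as in Lemma \ref{lem:nondeg}, put $\theta_h=dv-A_h(du)$. Then
\[
(\theta_h)_*=D^{-1}\circ\xi^T,\qquad D\big(\theta_h(Z)\big)=\xi^TZu\quad(Z\in\ft).
\]

\begin{lemma}\label{lem:lat}
The space $\Omega$ is a lattice. Modulo $\B$, every continuous functional $\fH\to\CC$ is the restriction of some $\theta_h$. The annihilator $\fp\subset\fL_\K$ of $\Omega$ is a subalgebra.
\end{lemma}

\begin{proof}
The forms $du_i^{(r)}$ and $\theta_{h_\nu}$ are a basis of $\Omega$. The restrictions of the former to $\fH$, and of the latter to $E$, lie in $\B$. Hence the map $\Omega\to\fL_\K^*/\B$ is a direct sum of two maps.

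The first sends a row $P$ of differential operators to $PW$ modulo operators of order $\le j$. Since $W$ is invertible, it is surjective with finite-dimensional kernel.

The annihilator of $\B$ in $\fH$ kills $\V$. So it acts on the $v_\nu$ by constants, and it does so faithfully. Hence the second map is defined over $\CC$ and is surjective. By Lemma \ref{lem:nondeg}(a), for all $h$ in its kernel, $\xi$ depends on a fixed finite set of coordinates.

By (ii), some non-trivial combination $\sum c_i\p_{G_i}$ kills these coordinates, where $c_i\in\K$ and the $G_i\in\F$ are non-degenerate of distinct orders. Then $\sum c_i(G_i)_*^\dagger\,\xi=0$. This matrix differential operator is invertible as a pseudodifferential operator, so its solutions form a finite-dimensional space over $\CC$. Thus $\Omega$ is a lattice.

Let $Y=\sum c_iY_i\in\fp$, a convergent sum with $c_i\in\K$ and $Y_i\in\fL$. Then $\sum c_iY_i$ is zero as a vector field. For $f\in\tV$ and $Y'\in\fL$ we get
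\[
df([Y',Y])=\sum_i c_i\,Y'Y_if=\Big(\sum_i c_i\,d(Y_if)\Big)(Y'),
\]
and the sum is finite. So the coadjoint action of $Y$ preserves $\Omega$, and hence $\ad Y$ preserves $\fp$.
\end{proof}

The use of polynomial identities to attach a curve to a lattice, as in the next lemma, is known from the theory of the Yang--Baxter equation; cf.\ \cite{A}.

\begin{lemma}\label{lem:tau}
There is $\tau\in\FF$, of positive degree in every $\FF_i$, such that $\tau\Omega\subset\Omega$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the associative $\K$-algebra, without unit, generated by $\ad\fp$. We first show that $\mathcal A$ contains an element of $\FF_\K$ of positive degree in every factor. We argue by induction on the number of factors, using only that $\fp$ is a lattice and a subalgebra.

The projection of $\fp$ to $\fL^i_\K$ is unbounded, and spans $\fL^i_\K$ over $\FF_{i,\K}$. By Burnside's theorem, the projection of $\mathcal A$ spans the algebra of all endomorphisms of $\fL^i_\K$. Let $r$ be the largest of the dimensions of the $\fL^i$. By \cite{F}, \cite{R} there is a multilinear non-commutative polynomial $c$ whose values on $r\times r$ matrices are scalar and not all zero. Such a polynomial vanishes on smaller matrices. Hence its values on $\mathcal A$ lie in $\FF_\K$.

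Let $\dim\fL^i=r$, and choose $x_1,x_2,\ldots\in\mathcal A$ with $c(x_1,x_2,\dots)_i\ne0$. The functionals $x\mapsto c(x'xx'',x_2,\dots)_i$, for $x',x''\in\mathcal A$, span the dual of the $i$-th matrix algebra. So one of them is unbounded on $\ad\fp$. Therefore some linear combination $\tau'$ of values of $c$ has positive degree on every factor of dimension $r$, and vanishes on the others.

Write $\fL_\K=\fL'\oplus\fL''$, where $\fL'$ is the sum of the factors of dimension $r$. The projection of $\fp$ to $\fL'$ is mapped by $\tau'$ into $\fp$, so it meets each ball in a finite-dimensional space. It follows that $\fp\cap\fL''$ is a lattice in $\fL''$. Adding to $\tau'$ the element given by induction for this lattice, we complete the first step.

Let $\mathcal O=\{\varphi\in\FF_\K\mid\varphi\Omega\subset\Omega\}$. It contains the element just found. Its elements of degree at most a given number form a finite-dimensional $\K$-space, as one sees by applying them to a form with non-zero components in all factors.

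For $Y\in\fL$ the Lie derivative $\mathcal L_Y$ preserves $\Omega$. We have $[\mathcal L_Y,\varphi]=Y(\varphi)$, where $Y$ acts on the coefficients of $\varphi$. So this finite-dimensional space is stable under derivations whose common kernel in $\K$ is $\CC$. Its reduced echelon basis therefore lies in $\FF$. A generic linear combination of this basis over $\CC$ is the required $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}]
Regard $\tau$ as an element $(\tau_a)$ of $E$, and put
\[
R=W\diag(\tau_a(D))\,W^{-1}.
\]
By \eqref{eq:dress}, $Z(R)=[Z_*,R]$ for all $Z\in\ft$. In particular, $R$ does not depend on the $v_\nu$. Its $i$-th row is $(\tau\,du_i)_*$, and $\tau\,du_i\in\Omega$. So its negative part is a finite sum $\sum c_\nu D^{-1}\circ\xi_\nu^T$. The columns $c_\nu$ are the unique solution of a linear system over $\V$. Hence $R$ is weakly non-local.

Now regard $\fL$ as a semisimple Lie algebra over $\CC((\tau^{-1}))$, with Killing form $(\cdot|\cdot)$. Identify $\fL_\K^*$ with $\fL_\K$ by means of $\res_\tau(\cdot|\cdot)$. The subalgebra $\fp$ is the $\K[\tau]$-span of a basis, so $(\fp|\fp)\subset\K[\tau]$, and $\Omega$ is the span of the dual basis. Hence the polynomials $q$ with $q\,(\Omega|\Omega)\subset\K[\tau]$ form a non-zero ideal. This ideal is stable under the derivations $Y\in\fL$, so its monic generator $q_0$ lies in $\CC[\tau]$.

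Let $q\in\CC[\tau]$ be a non-zero multiple of $q_0$. Then the non-degenerate symmetric form
\[
\langle\theta,\theta'\rangle=\res_\tau q\,(\theta|\theta')
\]
on $\fL_\K^*$ is defined over $\CC$ and vanishes on $\Omega\times\Omega$. It is the sum of a form on $E^*$ and a form on $\fH^*$.

Since the Killing form pairs $\mathsf x_\alpha$ with $\mathsf x_{-\alpha}$, the first summand is
\[
\sum_a\res\big(\iota_a(k)\,\theta(X_a(k))\,\theta'(X_{\bar a}(-k))\big)
\]
for an invertible $\iota\in E$. By symmetry, $\bar\iota=-\iota$. Let $J^0$ be the matrix with entries $\iota_a(D)$ in the positions $(a,\bar a)$ and zeros elsewhere, and put $J_q=WJ^0W^\dagger$. This operator is invertible and skewadjoint, and the first summand equals $\res(\theta_*J_q\theta'^\dagger_*)$. By \eqref{eq:dress} and Lemma \ref{lem:inv},
\begin{equation}\label{eq:Jinv}
Z(J_q)=Z_*J_q+J_qZ_*^\dagger,\qquad Z\in\ft .
\end{equation}
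In particular, $J_q$ has coefficients in $\V$. Put $J=J_{q_0}$. Then $J_{\tau^jq_0}=R^jJ$.

On $\B$ the second summand has finite rank. There it equals a finite sum $\sum g^{rr'}\theta(Z_r)\theta'(Z_{r'})$, with $g^{rr'}\in\CC$ and $Z_r\in\fH$. Put $K_r=Z_ru$. The equations $\langle du_i^{(j)},du_{i'}\rangle=0$, $j\ge0$, say that
\[
P=J_q+\sum g^{rr'}K_rD^{-1}\circ K_{r'}^T
\]
is a differential operator. So $J_q$ is weakly non-local, and (a) is proved.

Let $Z\in\fH$, and let $\chi:\fH\to\CC$ be the functional with $\langle\theta,\chi\rangle=\theta(Z)$ for all $\theta$. By Lemma \ref{lem:lat} there is $h$ such that $\theta_h-\chi\in\B$. Put $\eta_r=\theta_h(Z_r)-\chi(Z_r)\in\V$. The equations $\langle du_i,\theta_h\rangle=0$ give
\[
Zu=P\xi-\sum g^{rr'}K_r\,\eta_{r'},\qquad\text{where }D\eta_{r'}=K_{r'}^T\xi .
\]
This is the Hamiltonian form $Zu=J_q\,\delta h/\delta u$, which proves (c).

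It remains to prove the Jacobi identity for every $J_q$. The argument is a non-local version of one in \cite{KKV}. A weakly non-local operator is rational. By \cite[Sections 3, 4]{DK}, a skewadjoint rational operator defines a skewcommutative admissible $\lambda$-bracket. The defect $\mathcal J(f_1,f_2,f_3)$ of its Jacobi identity lies in $\V[[\lambda^{-1},\mu^{-1},(\lambda+\mu)^{-1}]][\lambda,\mu]$. It is obtained from its values $\mathcal J_{ijl}$ on generators by sesquilinearity and the Leibniz rules.

By \eqref{eq:Jinv}, $\p_F$ is a derivation of the $\lambda$-bracket. Hence
\[
\p_F\mathcal J_{ijl}=\mathcal J(F_i,u_j,u_l)+\mathcal J(u_i,F_j,u_l)+\mathcal J(u_i,u_j,F_l).
\]
Consider the tensor $(-\lambda)^{-\Delta_i}(-\mu)^{-\Delta_j}(\lambda+\mu)^{-\Delta_l}\mathcal J_{ijl}$. The last equation shows that its highest homogeneous component in $\lambda,\mu$ is killed by
\[
(-\lambda)^nA_F\otimes1\otimes1+(-\mu)^n\,1\otimes A_F\otimes1+(\lambda+\mu)^n\,1\otimes1\otimes A_F .
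\]
The eigenvalues $e_a(-\lambda)^n+e_b(-\mu)^n+e_c(\lambda+\mu)^n$ of this matrix are non-zero. So $\mathcal J=0$. Since $J_q$ is linear in $q$, this proves (b).
\end{proof}

\section{On the types of hierarchies in $\ell$ unknowns}\label{sec:6}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $(\Phi,w)$ be a regular pair of order $d$. Let $h$ now denote the Coxeter number, and let $o\le3$ be the order of $w$ modulo the Weyl group. Some basic invariant of the Weyl group, of degree $j\le h$, does not vanish at $\Lambda$. It is fixed by $w^o$, so $\eps^{jo}=1$. Since $|\Phi|=h\rk\Phi$, we get
\begin{equation}\label{eq:bound}
d\le oh,\qquad\rk\Phi\le o\,|\Phi|/d .
\end{equation}
Together with Theorem \ref{th:1}, this proves (a).

If $m$ is prime to $d$, then $\fh_m\neq0$ by Galois conjugation. This settles (b) unless $30$ divides $d$. In that case, by \eqref{eq:bound}, $\Phi$ is $E_8$ or is classical and different from $D_4$.

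In the classical case $w$ is a signed permutation of the standard coordinates. Cubing the coordinates of $\Lambda$ gives a non-zero eigenvector with eigenvalue $\eps^3$. In type $A$ its coordinates add up to zero, because $\eps^3\ne\pm1$. So $\fh_3\ne0$. For $E_8$ we have $d=30$, and the eigenvalues of $w$ are the eight primitive $30$th roots of unity. This proves (b).

For (c), put $d=|\Phi|/\ell$, and use \eqref{eq:bound} and the fact that $o$ divides $d$. This leaves the rows of the table, and also $D_4$ with $o=2$ and $d=12$. The latter is impossible, since no signed permutation of four letters has order $12$.

For $A_3$, the automorphism $w$ is minus a $3$-cycle, with eigenvalues $\eps,\eps^3,\eps^5$. The space $\fh_3$ is spanned by $(1,1,1,-3)$, on which one of the two orbits vanishes. In all other rows the characteristic polynomial of $w$ is the $d$-th cyclotomic polynomial. So $\fh_m$ is a line if $m$ is prime to $d$, and is zero otherwise.

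For $\ell=2$ and $\Phi=A_1$ or $A_2$ the two orbits are opposite, so the ratio for $m=2$ is $-1$. In the remaining rows, normalize $\Lambda$ so that the numbers $\alpha(\Lambda)$ lie in $\mathbb Q(\eps)$, and obtain $\Lambda'$ from it by $\eps\mapsto\eps^m$. The two orbits are represented by $\alpha(\Lambda)=1$ and $\alpha(\Lambda)=1\pm\eps$, with the sign $+$ for $B_2,G_2$ and $-$ for $A_4,D_4$. By \eqref{eq:eig} the ratio is $(1\pm\eps^m)/(1\pm\eps)^m$, which gives the last column.
\end{proof}

\begin{thebibliography}{MNW2}

\bibitem[A]{A} R. Abedin, {\it Geometrization of solutions of the generalized classical Yang--Baxter equation and a new proof of the Belavin--Drinfeld trichotomy}, preprint, 2021.

\bibitem[BDK]{BDK} A. Barakat, A. De Sole and V.G. Kac, {\it Poisson vertex algebras in the theory of Hamiltonian equations}, Japan. J. Math. \textbf{4} (2009), 141--252.

\bibitem[CLL]{CLL} H.H. Chen, Y.C. Lee and C.S. Liu, {\it Integrability of nonlinear Hamiltonian systems by inverse scattering method}, Phys. Scripta \textbf{20} (1979), 490--492.

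\bibitem[DF]{DF} F. Delduc and L. Feh\'er, {\it Regular conjugacy classes in the Weyl group and integrable hierarchies}, J. Phys. A \textbf{28} (1995), 5843--5882.

\bibitem[DJKM]{DJKM} E. Date, M. Jimbo, M. Kashiwara and T. Miwa, {\it Transformation groups for soliton equations. Euclidean Lie algebras and reduction of the KP hierarchy}, Publ. RIMS \textbf{18} (1982), 1077--1110.

\bibitem[DK]{DK} A. De Sole and V.G. Kac, {\it Non-local Poisson structures and applications to the theory of integrable systems}, Japan. J. Math. \textbf{8} (2013), 233--347.

\bibitem[DKW]{DKW} A. De Sole, V.G. Kac and M. Wakimoto, {\it On classification of Poisson vertex algebras}, Transform. Groups \textbf{15} (2010), 883--907.

\bibitem[DS]{DS} V.G. Drinfeld and V.V. Sokolov, {\it Lie algebras and equations of Korteweg--de Vries type}, J. Soviet Math. \textbf{30} (1985), 1975--2036.

\bibitem[F]{F} E. Formanek, {\it Central polynomials for matrix rings}, J. Algebra \textbf{23} (1972), 129--132.

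\bibitem[GHM]{GHM} M.F. de Groot, T.J. Hollowood and J.L. Miramontes, {\it Generalized Drinfel'd--Sokolov hierarchies}, Comm. Math. Phys. \textbf{145} (1992), 57--84.

\bibitem[HS]{HS} R. Hern\'andez Heredero and V.V. Sokolov, {\it The symmetry approach to integrability: recent advances}, arXiv:1904.01953.

\bibitem[KKV]{KKV} P. Kersten, I. Krasil'shchik and A. Verbovetsky, {\it Hamiltonian operators and $\ell^*$-coverings}, J. Geom. Phys. \textbf{50} (2004), 273--302.

\bibitem[MN]{MN} A.Ya. Maltsev and S.P. Novikov, {\it On the local systems Hamiltonian in the weakly non-local Poisson brackets}, Physica D \textbf{156} (2001), 53--80.

\bibitem[MNW1]{MNW1} A.V. Mikhailov, V.S. Novikov and J.P. Wang, {\it Symbolic representation and classification of integrable systems}, in: Algebraic theory of differential equations, London Math. Soc. Lecture Note Ser. 357, 2009, 156--216.

\bibitem[MNW2]{MNW2} A.V. Mikhailov, V.S. Novikov and J.P. Wang, {\it Global results on the classification of two-component integrable evolutionary systems}, arXiv:2606.25802.

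\bibitem[MS]{MS} A.G. Meshkov and V.V. Sokolov, {\it Integrable evolution equations with constant separant}, arXiv:1302.6010.

\bibitem[MSY]{MSY} A.V. Mikhailov, A.B. Shabat and R.I. Yamilov, {\it The symmetry approach to the classification of non-linear equations. Complete lists of integrable systems}, Russian Math. Surveys \textbf{42:4} (1987), 1--63.

\bibitem[R]{R} Yu.P. Razmyslov, {\it On a problem of Kaplansky}, Math. USSR Izv. \textbf{7} (1973), 479--496.

\bibitem[Sp]{Sp} T.A. Springer, {\it Regular elements of finite reflection groups}, Invent. Math. \textbf{25} (1974), 159--198.

\bibitem[SW]{SW} J.A. Sanders and J.P. Wang, {\it On the integrability of homogeneous scalar evolution equations}, J. Diff. Eq. \textbf{147} (1998), 410--434.

\bibitem[ZS]{ZS} V.E. Zakharov and E.I. Schulman, {\it Degenerative dispersion laws, motion invariants and kinetic equations}, Physica D \textbf{1} (1980), 192--202.

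\end{thebibliography}
\end{document}
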